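\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{pf}{\noindent{\it Proof}\qquad}{\hfill$\Box$\par\bigskip}
\newcommand{\R}{{\bf R}}
\newcommand{\Prob}{{\bf P}}

\begin{document}

\title{Phase transitions in hierarchical ferromagnets\\ and a conjecture of Dyson}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Existence and continuity of the phase transition are decided for Dyson's
hierarchical ferromagnet with spins on the unit sphere of $\R^n$, for all $n$,
all sequences of branching indices and all summable sequences of couplings. The
answer is given in terms of the coupling $E_k$ of a ball of level $k$ with its
complement.

For $n\ge2$ we prove Dyson's conjecture. An ordered phase exists if and only if
$\sum E_k^{-1}<\infty$, and the spontaneous magnetization $M$ is continuous in the
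temperature, so that there is no Thouless effect. For $n=1$ an ordered phase exists
if and only if $\kappa=\inf\{t>0:\sum e^{-tE_k}<\infty\}$ is finite, and then
$2\beta_cM(\beta_c)^2=\kappa$.

We also find the critical distribution of the mean spin for vector models with
slowly growing couplings. No small parameter is used.
\end{abstract}

\section{Introduction}

The subject of this paper is the phase transition in ferromagnets whose
interaction depends on an ultrametric distance. Such hierarchical models were
introduced by Dyson \cite{D1}. In his model the spins are grouped into nested
blocks of $2^j$ sites, and a block with total spin $S$ contributes $-4^{-j}b_j|S|^2$
to the energy. There are two basic questions. For which sequences $b_j$ is there a
spontaneous magnetization? Does it appear continuously or by a jump? A jump is
called the Thouless effect, after \cite{Th}.

In \cite{D2} the Thouless effect was proved for Ising spins and logarithmically
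growing $b_j$. In \cite{D3} Dyson considered Heisenberg spins and showed that
$\sum b_j^{-1}<\infty$ implies a phase transition. Dyson's conjecture, in the
formulation of \cite{BM}, says that for spins with a continuous symmetry this
condition is necessary and sufficient, and that there is no Thouless effect.

In \cite{BM} Bleher and Major proved the conjecture for regular, slowly increasing
couplings and for a class of single spin densities close to a Gaussian one. They
also discovered that in these models the normalized mean spin at the critical point
becomes uniformly distributed on a sphere. Their method is a perturbative
renormalization group analysis (see the review \cite{B}), and it does not cover
spins of fixed length, in particular the Heisenberg model itself.

Here we prove the conjecture for spins on the unit sphere of $\R^n$, $n\ge2$, with
no assumption on the regularity of the couplings or on the branching of the
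hierarchy. For irregular couplings the series $\sum b_j^{-1}$ has to be replaced by
the Green function of the associated random walk, and we show by an example that
this change is needed. The absence of order in the recurrent case is a statement
of Mermin--Wagner type, cf.\ \cite{BPK}. The main new assertion is the continuity
of the magnetization. We also prove the critical limit theorem of \cite{BM} for
spins of fixed length. The finer asymptotics near the critical point, obtained in
\cite{BM} in the perturbative class, are not considered here.

The same method settles both questions for Ising spins and gives the exact size of
the jump. Related results are known for translation invariant Ising models.
Continuity was proved in \cite{ADS} for reflection positive interactions with a
transient walk. For the inverse square chain a lower bound on the jump was
obtained in \cite{ACCN}, and equality in this bound is the subject of the preprint
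\cite{Bh}. In \cite{WLCY} a criterion for order and a lower bound on the jump were
found for general chains. These papers do not treat the hierarchical model, and we
do not use their results.

Our approach is to switch the couplings on continuously. The magnetization then
solves a Burgers equation, and the time variable runs through the eigenvalues of
the interaction on ultrametric wavelets \cite{KK}. We replace the couplings not yet
switched on by a mean field. The square of the resulting magnetization satisfies an
exact differential identity, formula (\ref{main}) below, in which the Lee--Yang
theorem confines the only unknown coefficient to a fixed interval.

Several ingredients are known. The Burgers equation was used for the Curie--Weiss
model in \cite{BZ}, and for a continuous version of the hierarchical spherical
model the flow of Lee--Yang zeros was studied in \cite{MCG}. The Lee--Yang property
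of hierarchical vector models is due to Kozitsky \cite{K}. The martingale used in
Section 5 is the usual one associated with the Polchinski equation, see \cite{BBD}.

The exposition proceeds in the following order.

In Section 2 we define the model and the spontaneous magnetization.

In Section 3 we derive the differential identity.

In Section 4 we prove Dyson's conjecture.

In Section 5 we treat Ising spins.

In Section 6 we find the limit distribution of the mean spin in zero field.

\section{Construction of the hierarchical model}

Fix integers $p_1,p_2,\ldots\ge2$, the branching indices, and put $N_0=1$,
$N_k=p_1\cdots p_k$. In the set $X=\{0,1,2,\dots\}$ the intervals
$[iN_k,(i+1)N_k)$ are called balls of level $k$. For $x\ne y$ let $|xy|$ be the
cardinality of the smallest ball containing $x$ and $y$. This is an ultrametric.

Fix a summable sequence $a_1,a_2,\ldots\ge0$ with infinitely many nonzero terms, and put
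\[
J(x,y)=\sum_{j:\,N_j\ge|xy|}\frac{a_j}{N_j},\qquad
\lambda_k=\sum_{j>k}a_j,\qquad \ell_k=N_k\lambda_k .
\]
Every positive summable interaction which is a nonincreasing function of the
distance has this form. For a ball $B$ of level $k$ put
\[
E_k=\sum_{x\in B,\;y\notin B}J(x,y),\qquad
G_k=\sum_{i\ge k}\Bigl(\frac1{N_i}-\frac1{N_{i+1}}\Bigr)\frac1{\lambda_i}.
\]
The operator $T\psi(x)=\sum_{y\ne x}J(x,y)(\psi(x)-\psi(y))$ defines a random walk
on $X$. Its diagonalization in the next lemma is a special case of that in \cite{KK}.

\begin{lemma}\label{green}
The Green function of this walk equals $G_0$ on the diagonal, and
\begin{equation}\label{Ek}
E_k=N_k\sum_{j>k}a_j\Bigl(1-\frac{N_k}{N_j}\Bigr),\qquad \ell_k/2\le E_k\le\ell_k .
\end{equation}
In particular $G_0<\infty$ if and only if $\sum E_k^{-1}<\infty$.
\end{lemma}

\begin{pf}
Let $P_j$ be the averaging over balls of level $j$. Then $T=\sum a_j(1-P_j)$. The
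range of $P_i-P_{i+1}$ is spanned by wavelets, that is, by functions with zero sum
which are supported in a ball of level $i+1$ and constant on balls of level $i$. On
this range $T=\lambda_i$. The projections $P_i-P_{i+1}$ add up to the identity and
have diagonal entries $N_i^{-1}-N_{i+1}^{-1}$, which gives the Green function.
Finally, $E_k=\langle1_B,T1_B\rangle$, and the $i$-th term of $G_0$ lies between
$1/(2\ell_i)$ and $1/\ell_i$.
\end{pf}

Let $\nu$ be the uniform probability measure on the unit sphere of $\R^n$,
$n\ge1$. For spins $\sigma_x$ in the ball $\Lambda_k=[0,N_k)$ write
$S_B=\sum_{x\in B}\sigma_x$ and $S=S_{\Lambda_k}$. The Hamiltonian, and the partition
function at inverse temperature $\beta>0$ in the field $h\in\R^n$, are
\[
H_k=-\sum_{j=1}^k\frac{a_j}{2N_j}\sum_{B\subset\Lambda_k\ {\rm of\ level}\ j}|S_B|^2,
\qquad
Z_k(h)=\int e^{-\beta H_k+\beta h\cdot S}\prod_{x\in\Lambda_k} d\nu(\sigma_x).
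\]
Dyson's model is the case $p_j=2$, $a_j=2^{1-j}b_j$.

Radial functions of $h$ are written as functions of $r=|h|$. Put
$\varphi(r)=\int e^{h\cdot\sigma}d\nu(\sigma)$, and let $Q_t=e^{t\Delta/2}$ be the
convolution with the Gaussian measure of covariance $t\cdot{\rm Id}$. Then
\begin{equation}\label{rec}
Z_0(r)=\varphi(\beta r),\qquad Z_k=Q_{a_k/(\beta N_k)}\bigl(Z_{k-1}^{p_k}\bigr).
\end{equation}
Since $|S|\le N_k$, the function $(\beta N_k)^{-1}\log Z_k$ increases by at most
$a_k/2$ at the $k$-th step. It therefore converges uniformly to a function $f(r)$,
which is even and convex in $r$ and continuous in $\beta$.

\begin{definition}
The spontaneous magnetization is the right derivative $M=M(\beta)=f'(0+)$. The
critical point is $\beta_c=\inf\{\beta:M(\beta)>0\}$.
\end{definition}

\begin{lemma}\label{mono}
The function $M(\beta)$ is nondecreasing and right continuous.
\end{lemma}

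\begin{pf}
The function $\log\varphi$ is even and convex, so $\partial_r\log\varphi(ry)$ is
nondecreasing in $y\ge0$. Hence so is $\varphi(r'y)/\varphi(ry)$ for $r'>r\ge0$. By
Chebyshev's inequality, for a measure $\rho$ on $[0,\infty)$ and a nondecreasing
function $\psi$, the ratio
\begin{equation}\label{ratio}
\int\psi(y)\varphi(ry)\,d\rho(y)\Big/\int\varphi(ry)\,d\rho(y)
\end{equation}
is nondecreasing in $r$, whenever the integrals converge.

For positive radial functions write $A\preceq A'$ if $A'/A$ is nondecreasing in $r$.
This relation is preserved by positive powers. It is preserved by $Q_t$, by
(\ref{ratio}) and the formula
\[
Q_tA(r)=C_t\,e^{-r^2/2t}\int_0^\infty A(y)\varphi(ry/t)e^{-y^2/2t}y^{n-1}dy .
\]
If $A(r)=\int\varphi(ry)\,d\rho(y)$ with $\rho$ compactly supported, then
$Q_tA(r)=\int\varphi(ry)e^{ty^2/2}d\rho(y)$, and (\ref{ratio}) gives
$Q_tA\preceq Q_{t'}A$ for $t\le t'$.

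The functions $Y_k^\beta(r)=Z_k(r/\beta)$ and their integer powers have this form.
They satisfy $Y_0^\beta=\varphi$ and
$Y_k^\beta=Q_{\beta a_k/N_k}((Y_{k-1}^\beta)^{p_k})$. By induction
$Y_k^\beta\preceq Y_k^{\beta'}$ for $\beta\le\beta'$. Since
\[
M(\beta)=\lim_{r\downarrow0}\lim_{k\to\infty}\frac1{N_kr}\log\frac{Y_k^\beta(r)}{Y_k^\beta(0)},
\]
$M$ is nondecreasing. It is also upper semicontinuous, because
$M=\inf_{r>0}(f(r)-f(0))/r$. Hence it is right continuous.
\end{pf}

\section{The Burgers equation and the Lee--Yang zeros}

For $0<s\le\lambda_0$ let $k$ be the least index with $\lambda_k\le s$, and put
\[
N(s)=N_k,\qquad D(s)=\frac1{\beta N(s)} .
\]
Let $Z(s,r)$ be the function $Z_k(r)$ with the last coupling $a_k$ replaced by
$\lambda_{k-1}-s$. For $s=\lambda_0$ it is $Z_0(r)$. Thus $s$ is the sum of the
couplings which are still absent. Put
\[
F(s,r)=D(s)\log Z(s,r),\qquad u(s,r)=\partial_rF(s,r).
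\]
Then $u$ is the mean magnetization per site, so for $r\ge0$ it is nondecreasing in
$r$ and $0\le u\le1$. Primes on $u$ and related functions denote derivatives in $r$.

The functions $F$ and $u$ are smooth on each strip
$\lambda_k\le s\le\lambda_{k-1}$. They are continuous in $(s,r,\beta)$, because
$Z(s,\cdot)\to Z_{k-1}^{p_k}$ as $s\uparrow\lambda_{k-1}$ inside the strip.
Identities with a derivative in $s$ are understood to hold outside the points
$\lambda_k$. We have $F(\lambda_k,\cdot)=(\beta N_k)^{-1}\log Z_k$ and
$|F(s,r)-f(r)|\le s/2$. By convexity in $r$,
\begin{equation}\label{conv}
\liminf_{s\to0}u(s,r)\ge M\quad\hbox{for each }r>0,\qquad
\limsup_{s\to0,\ r\to0}u(s,r)\le M .
\end{equation}
On each strip $-\partial_sZ=\frac12D\Delta Z$, which gives the radial Burgers equation
\begin{equation}\label{burgers}
-\partial_su=uu'+\tfrac12DV,\qquad V=u''+(n-1)(u/r)' .
\end{equation}

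The following lemma goes back to \cite{K}. We include a proof.

\begin{lemma}\label{LY}
For each $s$ there is a nonempty sequence $0<\zeta_1\le\zeta_2\le\cdots$ with
$\sum\zeta_j^{-2}<\infty$ such that
\begin{equation}\label{zeros}
Z(s,r)=Z(s,0)\prod_j\Bigl(1+\frac{r^2}{\zeta_j^2}\Bigr),\qquad
u(s,r)=2D(s)\sum_j\frac r{r^2+\zeta_j^2}.
\end{equation}
\end{lemma}

\begin{pf}
As a function of $z=r^2$, the partition function is entire, nonconstant and of
order at most $1/2$. By Hadamard's theorem it suffices to show that its zeros are
negative. For $\varphi$ this is the classical fact that the Bessel function
$J_{n/2-1}$ has only real zeros. By (\ref{rec}) it remains to check that $Q_t$
preserves the property.

In the variable $z$ we have $\Delta\Phi=4z\Phi_{zz}+2n\Phi_z$. Let $\Phi$ be a
nonconstant polynomial with negative zeros and $\Phi(0)>0$. The zeros $-y_i$ of
$\Phi_z$ are negative too, and for $\varepsilon>0$
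\[
\frac{\Phi+\varepsilon\Delta\Phi}{\Phi_z}
=\frac{\Phi}{\Phi_z}+4\varepsilon\sum_i\frac z{z+y_i}+2n\varepsilon .
\]
For ${\rm Im}\,z>0$ the first term has positive imaginary part and the others have
nonnegative imaginary part. So $\Phi+\varepsilon\Delta\Phi$ has only real zeros.
They are negative, since its coefficients are positive. By Hurwitz's theorem the
same holds for $Q_t\Phi=\lim_{i\to\infty}(1+t\Delta/2i)^i\Phi$.

Now let $\Phi=Z_{k-1}^{p_k}$. The Taylor coefficients of its partial products
increase to those of $\Phi$. The operator $Q_t$ maps powers of $z$ to polynomials
with nonnegative coefficients, and $Q_t\Phi$ is finite for $z\ge0$. By monotone
convergence the images of the partial products tend to $Q_t\Phi$ locally uniformly
in the complex plane, and Hurwitz's theorem applies again.
\end{pf}

For $r>0$ introduce the functions
\[
w=u-ru'=2D\sum_j\frac{2r^3}{(r^2+\zeta_j^2)^2},\qquad \theta=-\frac{r^2u''}{w}.
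\]
Since $w>0$, the ratio $u/r$ strictly decreases in $r$. Termwise differentiation of
(\ref{zeros}) gives
\begin{equation}\label{theta}
1+\theta=\frac{2D}{w}\sum_j\frac{2r^3}{(r^2+\zeta_j^2)^2}\cdot
\frac{4\zeta_j^2}{r^2+\zeta_j^2}.
\end{equation}
This is a weighted average of numbers in $(0,4)$. Therefore
\begin{equation}\label{V}
-1<\theta<3,\qquad V=-(n-1+\theta)\frac w{r^2}\le0 .
\end{equation}
For $n\ge2$ the sign of $V$ follows from $\theta>-1$. For $n=1$ it is the GHS
inequality \cite{GHS}: the magnetization of a finite Ising ferromagnet with pair
interactions is concave in a uniform nonnegative field.

For $h,c\ge0$, not both zero, the function
\begin{equation}\label{decr}
y\mapsto\frac{u(s,h+cy)}y=\frac{u(s,h+cy)}{h+cy}\Bigl(\frac hy+c\Bigr),\qquad y>0,
\end{equation}
strictly decreases to zero. So the equation $y=u(s,h+cy)$ has at most one positive
solution, and exactly one if $h>0$.

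\begin{definition}
The self-consistent magnetization $m(s)$ is the positive solution of
$m=u(s,sm)$. If there is none, that is, if $su'(s,0)\le1$, we put $m(s)=0$.
\end{definition}

For $y>0$ the conditions $m(s)>y$ and $m(s)<y$ are equivalent to $u(s,sy)>y$ and
$u(s,sy)<y$ respectively. Hence $m$ is continuous in $(s,\beta)$. The value
$m(\lambda_0)$ is the Curie--Weiss magnetization. It vanishes for
$\beta\lambda_0\le n$ and tends to $1$ as $\beta\to\infty$.

\begin{lemma}\label{char}
1) Let $0<s_0<s$ and $h>0$. Then $u(s_0,h)$ does not exceed the positive solution
of $y=u(s,h+(s-s_0)y)$.

2) The function $m(s)$ is nondecreasing, and $m(s)\to M$ as $s\to0$.

3) Where $m(s)>0$, we have, with $\theta(s)=\theta(s,sm(s))$,
\begin{equation}\label{main}
\frac{d}{ds}\,m(s)^2=\bigl(n-1+\theta(s)\bigr)\frac{D(s)}{s^2}.
\end{equation}
\end{lemma}

\begin{pf}
Let $s_0\ge0$, $h\ge0$, $c=s-s_0$, and let $y(s)$ be a positive solution of
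$y=u(s,r)$ with $r=h+cy$. At this point $cu'<cu/r\le1$, so the implicit function
theorem applies. By (\ref{burgers}),
\[
\frac{dy}{ds}=-uu'-\tfrac12DV+u'\Bigl(y+c\frac{dy}{ds}\Bigr).
\]
The terms $-uu'$ and $u'y$ cancel, and (\ref{V}) gives
\begin{equation}\label{dy}
\frac{dy}{ds}=\frac{D\,(n-1+\theta)\,w}{2r^2(1-cu')}\ge0 .
\end{equation}
If $s_0,h>0$, then $y(s_0)=u(s_0,h)$, and 1) follows.

If $s_0=h=0$, then $y=m$, $r=sm$ and $1-cu'=w/m$. The factor $w$ cancels in
(\ref{dy}), and we obtain (\ref{main}). The continuous function $m$ is
nondecreasing wherever it is positive, hence everywhere.

It remains to find the limit of $m$. Since $m(s)\le u(s,s)$, (\ref{conv}) gives
$\limsup_{s\to0}m(s)\le M$. Suppose $M>0$, and take $s_0=0$, $h>0$. For $t<s$ we have
$y(s)\ge y(t)\ge u(t,h)$, so $y(s)\ge M$ by (\ref{conv}). By (\ref{decr}) this
means $u(s,h+sM)\ge M$. Letting $h\to0$ we get $u(s,sM)\ge M$, that is, $m(s)\ge M$.
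\end{pf}

The next lemma shows that if the magnetization curve is flat to the right of the
self-consistent point, then it is flat to the left of it as well.

\begin{lemma}\label{flat}
Suppose that $m(s)>0$ for all $s$, and that the functions
\[
U_s(z)=\frac{u(s,zs\,m(s))}{m(s)}
\]
satisfy $\limsup_{s\to0}U_s(z)\le1$ for every $z>1$. Then, as $s\to0$, $U_s\to1$
locally uniformly in ${\rm Re}\,z>0$, and $\theta(s)\to0$. The assumptions hold
whenever $M>0$.
\end{lemma}

\begin{pf}
By (\ref{zeros}), $U_s$ is holomorphic in ${\rm Re}\,z>0$. Comparing it term by
term with $U_s(1)=1$, we find
\[
|U_s(z)|\le|z|\sup_{y\ge0}\frac{1+y}{|z^2+y|}.
\]
The right side is locally bounded and does not depend on $s$. For real $z>1$ we have
$U_s(z)\ge1$, so $U_s(z)\to1$. Vitali's theorem gives convergence in the half-plane,
together with the derivatives. Hence
$\theta(s)=-U_s''(1)/(1-U_s'(1))\to0$. The last statement follows from
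$m(s)\ge M$ and (\ref{conv}).
\end{pf}

\section{Vector spins}

Put $g(s)=\int_0^sD(t)t^{-2}dt$. Since
$1/N(t)=\sum_{i:\,\lambda_i\le t}(N_i^{-1}-N_{i+1}^{-1})$, termwise integration gives
\begin{equation}\label{g}
\beta g(\lambda_k)=\sum_{i\ge k}\Bigl(\frac1{N_i}-\frac1{N_{i+1}}\Bigr)
\Bigl(\frac1{\lambda_i}-\frac1{\lambda_k}\Bigr)=G_k-\frac1{\ell_k}.
\end{equation}
By Lemma \ref{green}, $g$ is finite if and only if $\sum E_k^{-1}<\infty$.

\begin{theorem}\label{dyson}
Let $n\ge2$.

1) If $\sum E_k^{-1}=\infty$, then $M(\beta)=0$ for all $\beta$.

2) If $\sum E_k^{-1}<\infty$, then $0<\beta_c<\infty$ and $M$ is continuous on
$(0,\infty)$. In particular $M(\beta_c)=0$. Moreover, for all $k$ and $\beta$,
\begin{equation}\label{bound}
0\le m(\lambda_k)^2-M(\beta)^2\le\frac{n+2}{\beta}\,G_k .
\end{equation}
\end{theorem}

\begin{pf}
1) Suppose $M>0$. Then (\ref{main}) holds on $(0,\lambda_0)$, and its right side has
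integral at most $1$. By Lemma \ref{flat}, $n-1+\theta(s)\ge1/2$ for small $s$.
Hence $g$ is finite, and $\sum E_k^{-1}<\infty$.

2) Integrate (\ref{main}) over the part of $(0,\lambda_k)$ where $m>0$. Using
$\theta<3$, Lemma \ref{char} and (\ref{g}), we obtain (\ref{bound}). Each
$m(\lambda_k)$ is continuous in $\beta$, and $G_k\to0$. So $M^2$ is a locally
uniform limit of continuous functions. Finally, (\ref{bound}) with $k=0$ shows that
$M=0$ for $\beta\le n/\lambda_0$ and that $M\to1$ as $\beta\to\infty$.
\end{pf}

\noindent{\bf Remark}\qquad In Dyson's model (\ref{Ek}) reads
\begin{equation}\label{Eb}
E_k=\sum_{i\ge1}2^{1-i}(1-2^{-i})\,b_{k+i}.
\end{equation}
If $b_j>0$ and $\limsup b_{j+1}/b_j<2$, then $E_k$ is comparable to $b_{k+1}$, and the
criterion of Theorem \ref{dyson} is exactly Dyson's condition $\sum b_j^{-1}<\infty$.

Monotonicity of $b_j$ is not enough for this. Let $k_1=1$,
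$k_{i+1}=k_i+\lceil2^{k_i}/i^2\rceil$, and $b_j=2^{k_i}/i^2$ for $k_i\le j<k_{i+1}$.
This sequence is nondecreasing, $\sum2^{-j}b_j<\infty$ and $\sum b_j^{-1}=\infty$.
But $\ell_k\ge2^{k+1}/i^2$ for $k_{i-1}\le k<k_i$. So $\sum\ell_k^{-1}<\infty$, and
the model has an ordered phase.

\section{Ising spins}

In this section $n=1$, and $u$ is extended to $r<0$ as an odd function. Put
\[
\kappa=\inf\Bigl\{t>0:\ \sum_ke^{-tE_k}<\infty\Bigr\}\in[0,\infty],\qquad
v(s)=\int_0^sD(t)\,dt .
\]
Let $W_s$ be a standard Brownian motion evaluated at time $v(s)$. By the zero--one law,
\[
\mu=\mu(\beta)=\limsup_{s\to0}\frac{W_s}s=-\liminf_{s\to0}\frac{W_s}s
\]
is almost surely a constant in $[0,\infty]$. We compute it by a variant of the
Kolmogorov--Petrovsky test.

\begin{lemma}\label{test}
We have $2\beta\mu^2=\kappa$.
\end{lemma}

\begin{pf}
The function $v$ is convex. By (\ref{Ek}),
$\beta v(\lambda_k)=\lambda_k/N_k-E_k/N_k^2$. The slope of $\beta v$ is at most
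$1/N_k$ to the left of $\lambda_k$ and at least $1/N_k$ to the right. So for $k\ge1$
\begin{equation}\label{line}
\beta v(s)\ge\frac s{N_k}-\frac{E_k}{N_k^2},\qquad
\hbox{with equality for }\lambda_k\le s\le\lambda_{k-1}.
\end{equation}

1) A standard Brownian motion ever meets the line $a+bv$, where $a,b>0$, with
probability $e^{-2ab}$. On $[\lambda_k,\lambda_{k-1}]$ we have
$s=E_k/N_k+\beta N_kv(s)$. Therefore, for $c>0$,
\[
\Prob\{W_s\ge cs\hbox{ for some }s\in[\lambda_k,\lambda_{k-1}]\}\le e^{-2\beta c^2E_k}.
\]
By the Borel--Cantelli lemma, $2\beta c^2>\kappa$ implies $\mu\le c$.

2) Let $\mu<c<c'<\infty$ and $3/4\le\gamma<1$, and for large $j$ put
$A_j=\gamma^{2j}/(2v(\gamma^j))$. Choose an integer $L$ such that $\eta=\gamma^L$
satisfies $c(1+\eta)<c'\sqrt{1-\eta}$. Almost surely $|W_s|\le cs$ for small $s$, so
only finitely many of the events
\[
W_{\gamma^j}-W_{\gamma^{j+L}}>c(1+\eta)\gamma^j
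\]
occur. Within each residue class of $j$ modulo $L$ these events are independent,
so their probabilities are summable. By convexity of $v$, the increment has variance
at least $(1-\eta)v(\gamma^j)$. The lower bound for the Gaussian tail now gives
$\sum_je^{-c'^2A_j}<\infty$. In particular $A_j\to\infty$.

The numbers $s_k=2E_k/N_k$ tend to zero, and $s_k^2/(2v(s_k))\le2\beta E_k$ by
(\ref{line}). Let $I_j$ be the set of $k$ with $\gamma^{j+1}<s_k\le\gamma^j$. For
$k\in I_j$ we have $A_j\le2\beta\gamma^{-2}E_k$. For $k<k'$ in $I_j$ we have
$E_{k'}/E_k\ge2\gamma\ge3/2$. Hence for large $j$
\[
\sum_{k\in I_j}e^{-2\beta\gamma^{-2}c'^2E_k}\le\sum_{i\ge0}e^{-c'^2(3/2)^iA_j}
\le2e^{-c'^2A_j}.
\]
Thus $\kappa\le2\beta\gamma^{-2}c'^2$. Now let $c'\downarrow\mu$ and $\gamma\uparrow1$.
\end{pf}

For an initial time $t>0$ consider the process
\begin{equation}\label{sde}
dR_s=u(s,R_s)\,ds+dW_s,\qquad t\le s\le\lambda_0 .
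\end{equation}
On this time interval the drift is bounded and Lipschitz in the space variable.
By It\^o's formula and (\ref{burgers}), $u(s,R_s)$ is a bounded martingale.

\begin{lemma}\label{gap}
If $M<\mu$, then $M=0$.
\end{lemma}

\begin{pf}
Take $M<c<\mu$. By (\ref{conv}) there is $\delta\in(0,\lambda_0]$ such that
$u(s,r)\le c$ for $0<s\le\delta$, $0\le r\le\delta$. Start (\ref{sde}) from $R_t=r$,
where $0<t,r<\delta$. Up to time $\delta$, and until $R$ leaves $(0,\delta)$,
\[
R_s\le r-W_t+cs+W_s .
\]
Since $c<\mu$, almost surely there is $\tau\in(0,\delta)$ such that $c\tau+W_\tau<0$
and $cs+W_s<\delta/2$ for all $s\le\tau$. For all sufficiently small $t$ and $r$ the
process $R$ then reaches $0$ before time $\tau$. So the probability that $R$ reaches
$0$ by time $\delta$ tends to $1$ as $(t,r)\to(0,0)$. Since $u(s,0)=0$ and $u\le1$,
optional stopping gives $u(t,r)\to0$. By (\ref{conv}), $M=0$.
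\end{pf}

In the other direction we have a criterion for order which involves $u$ at one
scale only. Let $0<c,\varepsilon<1$ be such that
$c_1=(1-\varepsilon)c-\varepsilon>0$. For $0<\delta\le\lambda_0$ put
\[
\pi(\delta)=\inf_{0<t\le\delta}
\Prob\bigl\{W_s-W_t>-\varepsilon^2t-c_1(s-t)\hbox{ for all }s\in[t,\delta]\bigr\}.
\]

\begin{lemma}\label{crit}
1) If $\pi(\delta)\,u(\delta,(1-\varepsilon)\varepsilon\delta)>c$ for some $\delta$,
then $M\ge c$.

2) The number $\pi(\delta)$ is nondecreasing in $\beta$. If $c_1>\mu$, then
$\pi(\delta)\to1$ as $\delta\to0$.
\end{lemma}

\begin{pf}
1) By (\ref{conv}) it suffices to show that $u(s,\varepsilon s)>c$ for all
$s\le\delta$. This holds at $s=\delta$. If it fails somewhere, let $t<\delta$ be the
largest point with $u(t,\varepsilon t)\le c$. Since $u$ is nondecreasing in $r$ and
$u/r$ is decreasing,
\[
u(s,r)\ge(1-\varepsilon)c\qquad\hbox{for }t\le s\le\delta,\quad
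r\ge(1-\varepsilon)\varepsilon s .
\]
Start (\ref{sde}) from $R_t=\varepsilon t$. Stop it when
$R_s=(1-\varepsilon)\varepsilon s$, or at time $\delta$ at the latest. Up to the
stopping time
\[
R_s-(1-\varepsilon)\varepsilon s\ge\varepsilon^2t+c_1(s-t)+W_s-W_t .
\]
So with probability at least $\pi(\delta)$ the process stays above the barrier up to
time $\delta$. In any case $u\ge0$ at the stopping point. Optional stopping gives
$u(t,\varepsilon t)\ge\pi(\delta)\,u(\delta,(1-\varepsilon)\varepsilon\delta)>c$, a
contradiction.

2) In law, $W$ is $\beta^{-1/2}$ times a process independent of $\beta$. This gives
the monotonicity. Let $\mu<c_0<c_1$ and $L=(c_1+c_0)/(c_1-c_0)$. With probability
tending to $1$ as $\delta\to0$, we have $|W_s|\le c_0s$ for all $s\le\delta$. On this
event, for $Lt\le s\le\delta$,
\[
W_s-W_t\ge-c_0(s+t)\ge-c_1(s-t).
\]
For the remaining $s$, Doob's inequality gives
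\[
\Prob\Bigl\{\max_{t\le s\le\min(Lt,\delta)}|W_s-W_t|\ge\varepsilon^2t\Bigr\}
\le\frac{L^2}{\varepsilon^4}\sup_{s\le\delta}\frac{v(s)}{s^2}.
\]
The variable $W_s/s$ is Gaussian with variance $v(s)/s^2$, and
$\Prob\{|W_s|>c_0s\}\to0$ as $s\to0$. Hence $v(s)/s^2\to0$, and the last bound tends
to zero uniformly in $t$.
\end{pf}

\begin{theorem}\label{ising}
Let $n=1$.

1) If $\kappa=\infty$, then $M(\beta)=0$ for all $\beta$.

2) If $\kappa<\infty$, then $0<\beta_c<\infty$, the function $M$ is continuous at
every $\beta\ne\beta_c$, and
\[
2\beta_cM(\beta_c)^2=\kappa .
\]
In particular, the Thouless effect occurs if and only if $0<\kappa<\infty$.
\end{theorem}

\begin{pf}
Statement 1) follows from Lemmas \ref{test} and \ref{gap}.

Let $\kappa<\infty$, so that $\mu(\beta)=\sqrt{\kappa/2\beta}$. We have
$\beta_c\ge1/\lambda_0$, since $M\le m(\lambda_0)$. Take $c=1/2$ and $\varepsilon=1/10$.
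Choose $\beta_1$ with $\mu(\beta_1)<c_1$, and then $\delta$ such that
$\pi(\delta)>3/4$ for all $\beta\ge\beta_1$. The magnetization $u(\delta,r)$ of a
fixed finite ferromagnet in a field $r>0$ tends to $1$ as $\beta\to\infty$. By
Lemma \ref{crit}, $M\ge1/2$ for large $\beta$. Thus $\beta_c<\infty$.

We claim that $M$ is left continuous at every $\beta_0$ with
$M(\beta_0)>\mu(\beta_0)$. Take any $c$ strictly between these two numbers. Choose
$\varepsilon$ and $\beta_1<\beta_0$ so that $c_1>\mu(\beta_1)$. As $\delta\to0$,
$\pi(\delta)\to1$ uniformly in $\beta\ge\beta_1$. At $\beta=\beta_0$ we have
$u(\delta,(1-\varepsilon)\varepsilon\delta)\to M(\beta_0)$ by Lemma \ref{flat}. Fix a
sufficiently small $\delta$. Since $u$ is continuous in $\beta$, the hypothesis of
part 1) of Lemma \ref{crit} holds for all $\beta$ near $\beta_0$. So $M\ge c$ there,
and the claim follows from the monotonicity of $M$.

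For $\beta>\beta_c$ Lemma \ref{gap} gives $M\ge\mu$. By right continuity
$M(\beta_c)\ge\mu(\beta_c)$. A strict inequality would make $M$ positive and left
continuous at $\beta_c$, whereas $M=0$ below $\beta_c$. Hence
$M(\beta_c)=\mu(\beta_c)$.

Finally, $M(\beta)>\mu(\beta)$ for $\beta>\beta_c$. For $\kappa=0$ this is clear, and
for $\kappa>0$ it holds because $M$ is nondecreasing and $\mu$ is strictly
decreasing. The claim and Lemma \ref{mono} give continuity at such $\beta$.
\end{pf}

\noindent{\bf Remark}\qquad In Dyson's model with $b_j\sim b\log j$, formula
(\ref{Eb}) gives $E_k\sim\frac43b\log k$. So the jump discovered in \cite{D2} has the
exact size
\[
M(\beta_c)^2=\frac3{8b\beta_c}.
\]
If $b_j/\log j\to\infty$, however slowly, the transition is continuous.

\section{Relation to the distribution of the mean spin}

Long range order can also be defined through the distribution of $S/N_k$ in zero
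field. We show that this leads to the same function $M$, and then we describe this
distribution at the critical point. Throughout, $S$ is distributed according to the
Gibbs measure of $H_k$ with $h=0$.

\begin{lemma}\label{laplace}
Let the assumptions of Lemma \ref{flat} hold, and put $m_k=m(\lambda_{k-1})$. Let
$k\to\infty$ along a sequence on which $a_k/\lambda_{k-1}$ is bounded away from zero
and $A_k=\beta a_kN_km_k^2\to\infty$. Then the law of $S/(N_km_k)$ converges to $\nu$.
\end{lemma}

\begin{pf}
Let $\xi$ be an independent standard Gaussian vector. Completing the square, we see
that $S/(N_km_k)+\xi/\sqrt{A_k}$ has a density proportional to
\[
e^{-A_k|y|^2/2}Z_{k-1}(a_km_k|y|)^{p_k}={\rm const}\cdot e^{-A_kI_k(|y|)},
\]
where
\[
I_k(r)=\frac{r^2}2-\int_0^rU_{\lambda_{k-1}}\Bigl(\frac{a_kz}{\lambda_{k-1}}\Bigr)dz .
\]
The integrand is nonnegative and nondecreasing in $z$, and it tends to $1$ for each
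$z>0$. So $I_k(r)\to r^2/2-r$ locally uniformly on $[0,\infty)$. The integrand
divided by $z$ is decreasing, so $I_k'(r)\ge r/4$ for $r\ge2$ and large $k$. Since
$A_k\to\infty$, the density concentrates on $|y|=1$. It is rotation invariant, and
$\xi/\sqrt{A_k}\to0$.
\end{pf}

\begin{theorem}\label{lro}
Let $n\ge1$ and $\beta>0$. Along every sequence of $k$ on which $a_k/\lambda_{k-1}$ is
bounded away from zero, the law of $S/N_k$ converges to the uniform measure on the
sphere of radius $M(\beta)$.
\end{theorem}

In Dyson's model with $\limsup b_{j+1}/b_j<2$ this applies to the whole sequence.

\bigskip

\begin{pf}
If $M>0$, then $\ell_k\to\infty$ by Theorems \ref{dyson} and \ref{ising}. So
$a_kN_k\to\infty$ along the sequence, $m_k\to M$, and Lemma \ref{laplace} applies.
If $M=0$, then for a unit vector $e$ and $\varepsilon>0$ Markov's inequality gives
\[
\Prob\{e\cdot S\ge\varepsilon N_k\}\le
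\exp\bigl(-\beta N_k(\varepsilon r-f(r)+f(0)+o(1))\bigr).
\]
This tends to zero if $r>0$ is small enough.
\end{pf}

\begin{theorem}\label{critical}
Let $n\ge2$, $p_k=p$ for all $k$, $a_{k+1}/a_k\to1/p$ and $G_0<\infty$. Then at
$\beta=\beta_c$ the law of
\[
\sqrt{\frac{\beta_c}{(n-1)G_k}}\;\frac S{N_k}
\]
converges to the uniform measure on the unit sphere.
\end{theorem}

In Dyson's model the assumptions are $b_{k+1}/b_k\to1$ and $\sum b_k^{-1}<\infty$,
and then $G_k\sim\frac14\sum_{j\ge k}b_j^{-1}$.

\bigskip

\begin{pf}
The assumptions imply $\lambda_{k+1}/\lambda_k\to1/p$, $a_k/\lambda_{k-1}\to1-1/p$,
$\ell_{k+1}/\ell_k\to1$ and $\ell_kG_k\to\infty$. Put $\ell(s)=sN(s)$. For
$\lambda_k\le s<\lambda_{k-1}$ we have $\ell_k\le\ell(s)\le p\ell_{k-1}$. Hence for
each fixed $L>1$ and all sufficiently small $s$,
\begin{equation}\label{slow}
\ell(t)\le2p\,\ell(s),\qquad s/L\le t\le s .
\end{equation}
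We check the assumptions of Lemma \ref{flat} at $\beta_c$ in four steps.

1) {\it We have $m(s)>0$ for all $s$.} Put $\chi(s)=u'(s,0)>0$. Equation
(\ref{burgers}) gives
\[
-\frac{d\chi}{ds}=\chi^2+\frac{n+2}6\,D\,u'''(s,0),
\]
and $u'''(s,0)<0$ by (\ref{zeros}). So $1/\chi(s)-s$ strictly decreases in $s$. If
$m(s_1)=0$, then $s_1\chi(s_1)\le1$, and therefore $s\chi(s)<1$ for a fixed $s<s_1$.
This strict inequality persists for $\beta$ slightly above $\beta_c$. It gives
$M\le m(s)=0$ there, a contradiction.

2) {\it The function $K(s)=sm(s)^2/D(s)=\beta\ell(s)m(s)^2$ tends to infinity as
$s\to0$.} Let $r=sm(s)$. If $\zeta_1\le r$, then
$m(s)\ge u(s,\zeta_1)\ge D/\zeta_1$ by (\ref{zeros}). So in every case
$\zeta_1/r\ge\min(1,1/K)$, and (\ref{theta}) gives
\[
n-1+\theta(s)\ge1+\theta(s)\ge2\min\bigl(1,K(s)^{-2}\bigr).
\]
By (\ref{slow}) and the monotonicity of $m$, we have $K(t)\le2pK(s)$ on $[s/L,s]$.
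Integrate (\ref{main}) over this interval and multiply by $\beta\ell(s)$. For small
$s$ we get
\[
K(s)\ge\frac{\log L}p\,\min\bigl(1,(2pK(s))^{-2}\bigr).
\]
Since $L$ is arbitrary, $K(s)\to\infty$.

By (\ref{main}), $s\,\frac d{ds}\log m^2=(n-1+\theta)/K\to0$. Consequently
\begin{equation}\label{mslow}
m(Ls)/m(s)\to1\qquad\hbox{for each fixed }L .
\end{equation}

3) {\it The function $q(s)=1-su'(s,sm(s))=w/m\in(0,1]$ tends to $1$.}
Differentiating and using (\ref{burgers}), we obtain
\[
s\frac{dq}{ds}=-q(1-q)+\tfrac12s^2DV'-s^3u''\frac{dm}{ds}.
\]
Since $r/(r^2+\zeta^2)={\rm Re}\,(r+i\zeta)^{-1}$, we have $|u'''|\le3w/r^3$. Also
$|u''|\le3w/r^2$ and $(u/r)''=u''/r+2w/r^3$. Hence $|V'|\le5nw/r^3$. Substituting
$r=sm$, $w=qm$ and (\ref{main}), we see that the last two terms are $O(q/K)$. Thus
\[
\frac{d\log q}{d\log(1/s)}=1-q+o(1).
\]
For each $\varepsilon>0$ and small $s$, this derivative exceeds $\varepsilon/2$ whenever
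$q\le1-\varepsilon$. So $q$ eventually reaches $1-\varepsilon$ and does not fall below
it again.

4) {\it We have $\limsup_{s\to0}U_s(z)\le1$ for $z>1$.} Fix $0<\varepsilon<1/12$, and put
$t=zs/\varepsilon$, $r_0=tm(t)$, $y_0=(1+\varepsilon)m(t)$. For $r\ge r_0$,
\[
|u''(t,r)|\le3u(t,r)/r^2\le3m(t)/r_0^2 .
\]
Since $zs\,m(s)+(t-s)y_0\le(1+2\varepsilon)r_0$, Taylor's formula at $r_0$ and step 3)
give, for small $s$,
\[
u\bigl(t,zs\,m(s)+(t-s)y_0\bigr)\le
m(t)\bigl(1+2\varepsilon(1-q(t))+6\varepsilon^2\bigr)<y_0 .
\]
By (\ref{decr}) and part 1) of Lemma \ref{char}, $u(s,zs\,m(s))<y_0$. With
(\ref{mslow}) this yields $\limsup U_s(z)\le1+\varepsilon$, and $\varepsilon$ is
arbitrarily small.

Lemma \ref{flat} now gives $\theta(s)\to0$. By Theorem \ref{dyson},
$m(0+)=M(\beta_c)=0$. Integrating (\ref{main}) we get $m(s)^2\sim(n-1)g(s)$, so
$m_k^2\sim(n-1)G_k/\beta_c$ by (\ref{g}). Finally,
$A_k\ge(a_k/\lambda_{k-1})K(\lambda_{k-1})\to\infty$, and the theorem follows from
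Lemma \ref{laplace}.
\end{pf}

\noindent{\bf Remark}\qquad One may use the Hamiltonian
$-\sum_{x<y}J(x,y)\,\sigma_x\cdot\sigma_y$, with $x,y\in\Lambda_k$, in place of $H_k$.
Up to a constant, this replaces the last coupling $a_k$ by a number in
$[a_k,\lambda_{k-1}]$. The function $f$ is unchanged and the proof of
Lemma \ref{laplace} still applies, so all four theorems remain valid.

\end{document}
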